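\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\D}{\mathsf{D}}
\numberwithin{equation}{section}

\begin{document}

\title{The long-term statistics of the Lorenz system\\ can be non-computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lorenz system is the standard example of a flow whose trajectories cannot be predicted but whose statistics can be simulated. For geometric Lorenz models this view is supported by a theorem: their attractors and physical measures are computable.

We show that it fails for the Lorenz equations themselves. For certain computable parameters, with $\beta=8/3$, the probability that a random trajectory converges to a given stable periodic orbit is Turing equivalent to the halting problem. In particular, no algorithm computes the long-term ensemble averages of this system.
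\end{abstract}

\section{Introduction}

The Lorenz system
\begin{equation}\label{lorenz}
\left\{\begin{array}{l}
x'=\sigma(y-x)\\ y'=\rho x-y-xz\\ z'=xy-\beta z
\end{array}\right.
\end{equation}
was proposed in \cite{Lor63} as a model of convection. Its solutions can be too sensitive to be followed numerically for long, so one asks statistical questions instead. One draws the initial condition from a probability measure $\nu$ and studies the ensemble averages
\[
\nu_T=\frac1T\int_0^T(\phi_t)_*\nu\,dt
\]
as $T\to\infty$, where $\phi_t$ is the flow. When several attractors coexist, the limit should record both the statistics on each of them and the probability of reaching it.

Gra\c{c}a, Rojas and Zhong \cite{GRZ} proved that a computable geometric Lorenz flow has a computable attractor and a computable physical measure. By Tucker's theorem \cite{Tuc02}, such flows model (\ref{lorenz}) at the classical parameters. Their argument uses uniform expansion, which need not hold at other parameters. This leaves a basic question: are the long-term statistics of (\ref{lorenz}) computable whenever its coefficients are?

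Negative answers to questions of this kind have come from two sources. The first is one-dimensional dynamics, where there are non-computable quadratic Julia sets \cite{BY06} and logistic maps with non-computable physical measures \cite{RY20}; see also \cite{RY26}. The second is simulation, in which a system is designed around a Turing machine. This gives non-computable basins of attraction \cite{GZ15,GZ24} and, in the recent work of Hirota \cite{Hir26}, non-computable basin probabilities for replicator equations. Neither method applies to (\ref{lorenz}). Its return maps are invertible and two-dimensional, and there are only three coefficients to adjust. We prove the following.

\medskip
\noindent\textbf{Main Theorem}. \emph{For every computable $\beta>0$, for instance $\beta=8/3$, there are computable $\sigma,\rho>0$ for which (\ref{lorenz}) has a hyperbolic attracting periodic orbit $\Gamma$ with the following properties. Let $\nu$ be normalized Lebesgue measure on $[-R,R]^3$, where $R$ is any sufficiently large integer.}
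\begin{itemize}
\item[(a)] \emph{The $\nu$-measure of the basin of $\Gamma$ is Turing equivalent to the halting problem.}
\item[(b)] \emph{There is a computable smooth function $\varphi$ whose time average exists along every trajectory, but for which $\lim_{T\to\infty}\int\varphi\,d\nu_T$ is not computable. Hence no weak$^*$ limit point of $\nu_T$ is a computable measure.}
\end{itemize}

To our knowledge this is the first non-computability theorem for the Lorenz equations at a fixed computable parameter. The parameter is far from the classical one: $\rho$ is large and $\sigma$ is close to $(2\beta+1)/3$. The physical measure on $\Gamma$ is computable, and what cannot be computed is its weight in the ensemble. We do not prove that $\nu_T$ itself converges.

The proof builds an infinite tower of renormalizations, each with a small hole. Trajectories perform a random walk on the levels of the tower, and $\Gamma$ lies at the bottom. In a unimodal map, a single critical value would have to create both the hole and the next level. In a dissipative diffeomorphism, the critical value splits according to the direction from which the orbit arrived. We use one part to open the hole and another to create the next level. This lets us prescribe every transition probability of the walk with only two parameters.

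Several ideas are borrowed. Random walks on renormalization levels come from Bruin, Keller, Nowicki and van Strien \cite{BKNS}, and the balance between landing and escaping also appears in \cite{AL22}. Our letters are the simple pieces of Yoccoz and Berger \cite{BeY}. The rescaling is that of \cite{PT93}, and the repeated use of a second parameter is in the spirit of \cite{BMP}. Return maps near the separatrix for large $\rho$ were obtained by asymptotic methods by Fowler \cite{Fow84} and Pokrovskii \cite{Pok86}. Lemma \ref{logtangency} is an anti-integrable argument in the sense of \cite{AA90}. No step is computer-assisted.

\section{Preliminaries}

\subsection{Computable analysis}

We follow \cite{Wei00}. A real number is \emph{computable} if an algorithm approximates it to any requested precision. It is \emph{lower semicomputable} if it is the supremum of a computable sequence of rationals. Such a number can be computed from the halting set $\mathcal K$. We fix a computable one-to-one enumeration $e(1),e(2),\dots$ of $\mathcal K$. A compactly supported probability measure is computable if integration against it is a computable operation. Such a measure gives computable integrals to computable functions.

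The flow of a polynomial vector field is computable from its coefficients \cite{GZB09}. Computable holomorphic functions are effectively closed under composition, differentiation, and passage to the fixed point of a uniform contraction. The same holds for passage to a nondegenerate solution of an equation that has only one solution in a given domain. Strict inequalities between computable numbers are semi-decidable.

\subsection{H\'enon-like families}

\begin{definition}
A \emph{H\'enon-like family of size $N$} is a family of recurrences $x_{i+1}=f(x_i,x_{i-1})$ with
\begin{equation}\label{henon}
f(x,y)=a+x^2\bigl(1+\varepsilon_1(x)\bigr)-by\bigl(1+\varepsilon_2(x,y)\bigr),\qquad b=e^{-\Lambda}.
\end{equation}
The functions $\varepsilon_1,\varepsilon_2$ also depend on the parameters $(a,\Lambda)$. They are holomorphic for $|x|,|y|<5$, $|a|<3$, $|\Lambda-N|<1$, real for real arguments, and bounded by $\omega=N^{-4}$.
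\end{definition}

We identify the recurrence with the map $(y,x)\mapsto(x,f(x,y))$. For fixed $\beta$, the Lorenz system \emph{contains} the family if each real $(a,\Lambda)$ is assigned a pair $(\sigma,\rho)$ and a smooth embedding of the square $|x|,|y|<5$ as a cross-section, such that this map is the first return map whenever its image lies in the square. The family is \emph{computable} if $N$, $\varepsilon_1$, $\varepsilon_2$ and $(a,\Lambda)\mapsto(\sigma,\rho)$ are computable.

All our families come from the following rescaling. Let $P(Y,X)$ and $U(X,X')$ be holomorphic on a fixed polydisc about $0$ and real for real arguments. Put
\[
G(Y,X,X')=P(Y,X)-U(X,X'),\qquad J(Y,X)=-\frac{P_Y(Y,X)}{U_{X'}(Y,X)}.
\]
We assume that $G$ is uniformly close to a function of $X$ alone with a nondegenerate critical point near $0$, with fixed bounds. We also assume that $U_{X'}$ and $J$ do not vanish, that $J>0$ for real arguments, and that $\log U_{X'}$ and $\log J$ have gradients at most $Q$, where $Q\ge1$. Let $X_*$ solve $G_X(X_*,X_*,X_*)=0$. With all arguments equal to $X_*$, set
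\[
g=G,\qquad\kappa=\tfrac12G_{XX},\qquad w=U_{X'}/\kappa,\qquad e^{-\lambda}=J,\qquad\delta=Q|w|+|e^{-\lambda}|.
\]

\begin{lemma}\label{rescale}
Suppose that $\delta$ is small and $|g/\kappa w^2|<4$. In the variable $z=(X-X_*)/w$, translated by $O(\delta)$, the recurrence $G(X_{i-1},X_i,X_{i+1})=0$ has the form (\ref{henon}), with
\[
a=g/\kappa w^2+O(\delta),\qquad\Lambda=\lambda,\qquad\varepsilon_1,\varepsilon_2=O(\delta).
\]
Suppose also that the data depend holomorphically on two parameters, for which $(g,\lambda)$ are coordinates on $\{|g|<g_0,\ |\lambda-N|<2\}$. If $|w|^2\ll g_0$, $\delta\le N^{-5}$ and $N$ is large, we obtain a H\'enon-like family of size $N$.
\end{lemma}

\begin{proof}
Let $y,z,z'$ be the rescaled $Y,X,X'$. Integrate $P_Y=-JU_{X'}$ in $Y$ and $U_{X'}$ in $X'$, expand in $X$, and divide by $\kappa w^2$. The equation $G=0$ becomes
\begin{equation}\label{rescaled}
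\begin{split}
z'\bigl(1+O(Q|w|(|z|+|z'|))\bigr)={}&\frac{g}{\kappa w^2}+z^2\bigl(1+O(|wz|)\bigr)\\
&-e^{-\lambda}y\bigl(1+O(Q|w|(|y|+|z|))\bigr).
\end{split}
\end{equation}
For $|y|,|z|<6$, its solution $z'=F(z,y)$ equals $g/\kappa w^2+z^2+O(\delta)$, and $F_y=-e^{-\lambda}(1+O(\delta))$. Translating both variables by the root of $F_z(z,z)=0$ gives (\ref{henon}).

For the last statement, Rouch\'e's theorem shows that $g=\tilde a\kappa w^2$ has exactly one solution with $|g|<g_0$ for each $|\tilde a|<4$. The map $\tilde a\mapsto a$ is close to the identity.
\end{proof}

The translation by $O(\delta)$ is absorbed by the error terms below, and we omit it from the notation.

\section{Non-computability of basin volumes}

In this section we reduce the Main Theorem to the existence of one H\'enon-like family.

\begin{theorem}\label{thmA}
There is $N_*$ such that, if the Lorenz system contains a computable H\'enon-like family of size at least $N_*$, then (a) and (b) of the Main Theorem hold at some computable parameter of this family.
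\end{theorem}

Proposition \ref{step} constructs the tower, one level at a time. Proposition \ref{transitions} estimates the transitions between levels. We then choose the transition probabilities so that they encode $\mathcal K$.

The size $N$ is always large. The positive constants $c,C$, and those implicit in $O$ and $\asymp$, do not depend on the family. The symbol $o(1)$ refers to $N\to\infty$. Domains are shrunk slightly when Cauchy's estimates are used.

\subsection{Letters, words and states}

For $a$ near $-2$, the map has saddles near $(2,2)$ and $(-1,-1)$. Their local stable manifolds, and the other preimages of these, are holomorphic graphs $x=S^\pm(y)$ and $x=\tilde S^\pm(y)$ over $|y|<4$. They have slope $O(b)$ and satisfy
\begin{equation}\label{stable}
f(S^\pm(y),y)=S^+(S^\pm(y)),\qquad f(\tilde S^\pm(y),y)=\tilde S^-(\tilde S^\pm(y)).
\end{equation}
Define $\mu$ by $a-S^-(0)=b\mu$. Since $S^-(0)=-\frac12(1+\sqrt{1-4a})+O(\omega)$, we may use $(\mu,\Lambda)$ as parameters on
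\[
\mathcal P=\{|\mu|<20,\ |\Lambda-N|<1/2\}.
\]
There $a=-2+O(\omega)$, $S^\pm=\pm2+O(\omega)$ and $\tilde S^\pm=\pm1+O(\omega)$. We fix the scales
\[
M=\lfloor N/4\rfloor,\qquad\zeta=\tfrac{2\pi}{3}2^{-M},\qquad r=e^{-0.1N},\qquad\theta=e^{-0.07N},\qquad\tau=e^{-0.003N}.
\]
Note that $b^{0.18}\ll\zeta\ll b^{0.17}$. The \emph{cell} of the family is the set of real parameters with $|\mu|\le10$ and $|\Lambda-N|\le\tau$.

Write $X=2\cos\vartheta$, and let $\mathbb D=\{X:|\vartheta-\pi/2|<0.7\}$ and $\mathbb E=\{|X-5.5|<3\}$.

\begin{lemma}\label{dwell}
Let $2\le n\le10N$, $|x_0|<4$ and $X\in\mathbb D\cup\mathbb E$. There is a unique orbit segment $x_0,x_1,\dots,x_n=X$ with $x_1$ near $-2\cos(\vartheta/2^{n-1})$ and $x_i$ near $2\cos(\vartheta/2^{n-i})$ for $1<i<n$. It is holomorphic in all the data, and
\[
\Xi_n(x_0,X):=x_1-S^-(x_0)=4\sin^2(\vartheta/2^n)\,(1+O(N\omega)).
\]
\end{lemma}

\begin{proof}
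Solve the $i$-th equation for $x_i$ in terms of its neighbours. The resulting system is an $O(\omega)$-perturbation of the contraction $x_i=\pm\sqrt{2+x_{i+1}}$. This gives the segment, within $O(\omega)$ of the stated one.

Put $d_1=x_1-S^-(x_0)$ and $d_i=x_i-S^+(x_{i-1})$ for $i>1$. By (\ref{stable}),
\[
d_2=d_1(x_1-2+O(\omega)),\qquad d_{i+1}=d_i(x_i+2+O(\omega))\quad(i>1).
\]
These factors and $d_n=X-2+O(\omega)$ are bounded away from zero. Comparing their product with the one for $x^2-2$ gives the formula.
\end{proof}

A \emph{curve} is a holomorphic function $\gamma$ with $|\gamma|<3$. We view it as the set of initial conditions $(x_{-1},x_0)=(\gamma(x),x)$. Its \emph{fold} is
\[
\Phi_\gamma(x)=f(x,\gamma(x))-S^-(x)=x^2(1+\varepsilon_1(x))+O(b).
\]

A \emph{letter} is a pair $(\pm,n)$ with $2\le n\le2M$. For a curve over $\mathbb D$ and $X\in\mathbb D$, the equation $\Phi_\gamma(x_0)=\Xi_n(x_0,X)$ has exactly two solutions
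\[
x_0=\pm2\sin(\vartheta/2^n)(1+O(N\omega)),
\]
because $4^{-2M}>b^{0.7}$. Thus each letter defines an inverse branch of the dynamics, and $x_{n-1}$ defines a new curve over $\mathbb D$.

In the angle coordinate, this branch is $\vartheta\mapsto\pi/2\mp2^{-n}\vartheta(1+O(N\omega))$. It contracts $\mathbb D$ well inside itself. Summing a geometric series, we see that any composition of letters has distortion $1+O(N\omega)$ in this coordinate, and is within $O(N\omega)$ of the corresponding branch for $x^2-2$.

A \emph{word} $W$ consists of an integer $n$ with $2\le n\le10N$, followed by a possibly empty list of letters $(\pm,n_j)$ with $n_j\le M$. Its length is $|W|=n+\sum n_j$. Treat $x_0$ as a parameter, and apply the letters to the curve $x_{n-1}$ of Lemma \ref{dwell}. We obtain holomorphic functions $\Xi_W$ and $V_W$ such that the orbit with $x_1=S^-(x_0)+\Xi_W(x_0,X)$ ends, at time $|W|$, with the entries $V_W(x_0,X),X$. Moreover,
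\begin{equation}\label{XiW}
\Xi_W=\Xi_W^0(X)(1+O(N\omega)),\qquad|\Xi_W|\asymp4^{-n},\qquad|\partial_{x_0}\Xi_W|+|\partial_X\Xi_W|\le C|\Xi_W|,
\end{equation}
where $\Xi^0_W$ is the corresponding function for $x^2-2$.

Now let the parameters be real. The \emph{strip} is the set $\tilde S^-(y)\le x\le\tilde S^+(y)$. The \emph{zone} consists of the points of the strip that do not revisit it within $M$ steps. By (\ref{stable}), the part of a real curve $\gamma$ in the strip is the union of the following intervals:
\begin{itemize}
\item one interval for each letter with $n\le M$, mapped onto the part of the new curve in the strip;
\item the interval $Z_\gamma$ in the zone, whose endpoints are $\pm\zeta(1+O(N\omega))$.
\end{itemize}
By bounded distortion, almost every point of the strip reaches the zone. A point of the zone with $x_1-S^-(x_0)>b^5$ that returns to the zone does so along a word with $n>M$.

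The \emph{cylinder} of $W$ is the interval of values of $x_1-S^-(0)$ for which the orbit with $x_0=0$ follows $W$ into the strip. Its length is $\asymp|\partial_X\Xi_W|$. Two cylinders are nested if one word extends the other. Otherwise they have disjoint interiors.

\begin{definition}
A \emph{state} is a real curve $\gamma$ over $D_r=\{|X|<r\}$ that extends to a holomorphic family of orbit segments $x_{-3},x_{-2},x_{-1}=\gamma(X),X$ with entries bounded by $3$. Its \emph{type} is $\A$, $\B$, $\C$ or $\D$ according as the signs of $(x_{-1},x_{-2})$ are $(-,-)$, $(-,+)$, $(+,-)$ or $(+,+)$.
\end{definition}

The four types are produced by the last letters $(-,2)$, $(+,2)$, $(\pm,3)$, and $(\pm,n)$ with $n\ge4$, respectively. We have $x_{-1}\approx\pm\sqrt2$ and $|x_{-2}|\approx\sqrt{2\pm\sqrt2}$.

The fold of a state satisfies $\Phi_\gamma''=2+O(\omega)$ and has a critical point $c_\gamma=O(b)$. Its critical value is
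\begin{equation}\label{values}
v_\gamma=b(\mu+\sqrt2+O(\omega))\ \text{ for }\A,\B,\qquad v_\gamma=b(\mu-\sqrt2+O(\omega))\ \text{ for }\C,\D.
\end{equation}
At fixed $X$, implicit differentiation gives $\partial x_{-1}/\partial x_{-2}=(1+o(1))\,b/2x_{-1}$ and $\partial x_{-2}/\partial x_{-3}=O(b)$. Also $f_y=-b(1+o(1))$. Hence folds of the same type differ by $O(b^3)$, while
\begin{equation}\label{split}
\Phi_\B-\Phi_\A\asymp b^2,\qquad\Phi_\C-\Phi_\D\asymp b^2.
\end{equation}
These differences are positive on the real axis and are $O(b^2)$ on $D_r$. We write $v_\A$ and $v_\D$ for the critical values of the states of those types with $x_{-3}\equiv0$. They are holomorphic on $\mathcal P$.

\subsection{The tower of renormalizations}

Let $W$ be a word with $4^{-n}\asymp b$ and $|W|\le N$, containing at least one letter. Successive returns along $W$ satisfy $G=0$, where
\[
P(Y,X)=\Phi_{V_W(Y,\cdot)}(X),\qquad U=\Xi_W.
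\]
The Jacobian of $(x_0,x_1)\mapsto(x_{|W|-1},x_{|W|})$ equals $\partial_{x_0}V_W/\partial_X\Xi_W$. Hence $J$ is the product of $|W|$ values of $-f_y$. Lemma \ref{rescale} therefore applies with $Q=O(1)$ and $\kappa=1+o(1)$. On $\mathcal P$ we have
\begin{equation}\label{data}
\begin{gathered}
|w|\asymp b\,2^{-\sum n_j},\qquad\lambda=|W|\Lambda+O(N\omega),\\
g/b=\mu\pm\sqrt2-\Xi_W^0(0)e^\Lambda+O(N\omega).
\end{gathered}
\end{equation}
The sign is that in (\ref{values}) for the type produced by $W$. More precisely, $g$ is the critical value for this type, minus $\Xi_W(0,0)$, up to $O(b^2)$.

The next proposition constructs a new level. At the same time it creates either a hole or a sink in the old one.

\begin{proposition}\label{step}
Take a H\'enon-like family of size $N$, and choose one of the requirements below.
\begin{itemize}
\item[(H)] Every state of type $\D$ has $v_\gamma=-h^2(1+O(N^{-5}))$, where $h=2q|w|$ and $q\in[1/N,N]$ is a given rational number.
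\item[(S)] There is an attracting cycle whose visits to the zone have $x_{-1}>0$, and whose basin contains an interval of length $\asymp b$ in each state of type $\C$.
\end{itemize}
Then there is a word $W_*$ ending in $(-,2)$, with $4^{-n}\asymp b$ and $2^{-\sum n_j}\asymp b^{0.01}$, such that rescaling along $W_*$ gives a H\'enon-like family of size $N'\in[N^2/2,N^2]$. The cell of the new family is contained in the old cell. On it the chosen requirement holds, and $v_\A=\Xi_{W_*}(0,0)+O(b^2)$. The new family and the map from new to old parameters are computable from the given data.
\end{proposition}

From now on $g,\kappa,w,\lambda$ refer to $W_*$, so that $|w|\asymp b^{1.01}$.

\medskip
\begin{proof}
For (H), put $E_0=v_\D/b$ and $\xi^\circ=0$. For (S), take the word $W^\circ=(n^\circ;(+,3))$, with $n^\circ$ chosen so that $\xi^\circ=\Xi^0_{W^\circ}(0)$ lies between $e^{-N}/5$ and $e^{-N}$. Put $E_0=g^\circ/b$, where $g^\circ$ is the quantity $g$ for $W^\circ$. In both cases
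\[
E_0=\mu-\sqrt2-\xi^\circ e^\Lambda+O(N\omega).
\]
Let $p_0$ be the real zero of $E_0$ with $\Lambda=N$. At $p_0$ we have $v_\A=\xi^\circ+(2\sqrt2+o(1))b$.

We choose $W_*$ at $p_0$. Follow the orbit with $x_0=0$ and $x_1-S^-(0)=v_\A$, recording letters until $2^{-\sum n_j}<\tau/N$. If we first meet the zone, or a letter with $2^{-n_j}<\tau/N$, we use instead a letter with $2^{-n_j}\asymp\tau/N$ and stop. The resulting cylinder lies within $O(b\tau/N)$ of $v_\A$, and $2^{-\sum n_j}\ge c(\tau/N)^2\gg b^{0.01}$. Appending copies of $(-,2)$ gives a word that ends in $(-,2)$ and satisfies
\begin{equation}\label{search}
b^{0.01}/8<2^{-\sum n_j}<b^{0.01},\qquad|\Xi_{W_*}(0,0)-v_\A|<b\tau/\sqrt N.
\end{equation}
Any word with these properties will do, so one can be found by search. Its length is between $0.7N$ and $0.8N$.

Let $E=E_0+4q^2w^2/b$ for (H), and $E=E_0$ for (S). Let $E_*=(g+2\kappa w^2)/b$. Both $E$ and $E_*$ are $O(\tau/\sqrt N)$ at $p_0$. By (\ref{data}) and Cauchy's estimates, the Jacobian of $(E,E_*)$ with respect to $(\mu,\Lambda)$ near $p_0$ is
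\[
\bigl(\xi^\circ-\Xi^0_{W_*}(0)\bigr)e^\Lambda+o(1)=-2\sqrt2+o(1).
\]
So $E$ and $E_*$ have a common real zero $p_1$ within $O(\tau/\sqrt N)$ of $p_0$. Put $N'=\lambda(p_1)$.

By (\ref{data}), both $(g/b,\lambda/|W_*|)$ and $(E_*,\lambda/|W_*|)$ are uniformly bi-Lipschitz coordinates on a neighbourhood of $p_1$ of fixed size. Thus Lemma \ref{rescale}, with $g_0\asymp b$, gives a family of size $N'$.

On the new cell, the new parameter $a$ is $-2+O(N^{-8})$, and $|\lambda-N'|\ll b^3$. Hence $E_*=O(N^{-8}w^2/b)$, and the new cell lies within $O(N^{-8}w^2/b)$ of $p_1$. It is therefore contained in the old cell, and on it
\[
bE=O(N^{-8}w^2),\qquad g=O(w^2).
\]
The second estimate gives the formula for $v_\A$. The first gives (H), since $h^2\ge4w^2/N^2$ and folds of type $\D$ agree up to $O(b^3)$.

For (S), the word $W^\circ$ has scale $w^\circ\asymp b$, and $g^\circ=o(b^2)$. Its rescaled recurrence is therefore $z^2+o(1)$. This has an attracting fixed point whose basin contains $|y|,|z|\le1/2$. Replacing the fold by any other fold of type $\C$ changes the first step by $O(b^3/b^2)$. So the points with $|z|\le1/4$ on any such state lie in the basin.

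Apart from the two searches for words, we have only solved nondegenerate holomorphic equations. The construction is therefore effective.
\end{proof}

Call the family of Theorem \ref{thmA} level $0$. Define
\begin{equation}\label{Ls}
L_0=1,\qquad L_s=4^{-s}+4^{-e(s)},\qquad q_s=L_s/L_{s-1}\quad(s\ge1).
\end{equation}
Apply Proposition \ref{step} with (S) at level $0$, and then with (H) and $q=q_s$ at each level $s\ge1$. The sizes satisfy $N_s\ge2(N_0/2)^{2^s}$, so $q_s\in[1/N_s,N_s]$ as required.

The parameter polydisc of level $s+1$ is mapped into the part $|a|\le2.5$, $|\Lambda-N_s|\le1/2$ of the polydisc of level $s$. By the Schwarz lemma, the images of these polydiscs in level $0$ shrink at a fixed geometric rate. Hence the nested cells have a single common point, and this point is computable. We work at this parameter from now on. Let $\Gamma$ be the periodic orbit of the flow given by (S).

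\subsection{Transitions between levels}

At each level, the points of the strip that never reach the zone have zero area. Call a state \emph{typical} if the orbit of almost every point on it avoids all these sets.

\begin{proposition}\label{transitions}
Let $\gamma$ be a typical state of level $s\ge1$. Write $N=N_s$ and $N_-=N_{s-1}$. Then $Z_\gamma$ is the disjoint union of a remainder and of intervals $\psi(Z_{\gamma'})$. Here $\gamma'$ is a typical state of level $s-1$, $s$ or $s+1$, and $\psi$ is a real univalent map from the disc of $\gamma'$ into $D_r$. The orbit of the point $\psi(X)$ of $\gamma$ passes through the point $X$ of $\gamma'$. The proportions of $Z_\gamma$ occupied are as follows:
\begin{itemize}
\item[(i)] $\frac14+O(N^{-3})$ for level $s$ and each given type;
\item[(ii)] $(2|w|/\zeta)(1+O(1/N))$ for level $s+1$ if $\gamma$ has type $\A$, and $0$ otherwise;
\item[(iii)] $(h/\zeta)(1+O(1/N_-))$ for level $s-1$ if $\gamma$ has type $\D$, and $0$ otherwise;
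\item[(iv)] $O\bigl((|w|/N+h/N_-)/\zeta\bigr)$ for the remainder.
\end{itemize}
\end{proposition}

\begin{proof}
We discard small sets around the critical points. For each remaining point, we follow its orbit to a zone and construct $\psi$ backwards along it.

A \emph{target} at time $j$ is a holomorphic function $T(X,y)$ such that the orbit with consecutive entries $y,T(X,y)$ follows the same words as the given orbit and ends at $X$. Here $X$ ranges over the disc of the final level. The \emph{spread} of $T$ is its largest distance from the $j$-th entry of the given orbit. Targets are pulled back by the following consequence of Rouch\'e's theorem.

\smallskip
(P) \emph{Let $d=|x_j-c_0|$, and suppose that $\Phi'(x)=2(x-c_0)(1+o(1))$ for $|x-x_j|\le d/2$. Let $T$ be holomorphic in $x$ on this disc and in some other variables, with $|T-\Phi(x_j)|\le\Delta=o(d^2)$. Then $\Phi(x)=T$ has a unique solution in the disc. It is holomorphic in the other variables and has spread at most $(1+o(1))\Delta/2d$.}

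\smallskip
\emph{Step 1: single returns.} Suppose that $x_0\in Z_\gamma$ first returns to the zone along $W$, arriving at $X_0$. Put $d=|x_0-c_\gamma|$. By (\ref{XiW}), the spread of $\Xi_W(x,X)$ for $|x-x_0|\le d/2$ and $X\in D_r$ is
\begin{equation}\label{spread}
O\bigl(r|\partial_X\Xi_W|+d\,|\Xi_W|\bigr).
\end{equation}
We claim that this is $O(\theta d^2)$ in two cases.

In the first case, $\gamma$ has type $\C$ or $\D$, and $d\ge|w|/N$. By (H) and (\ref{split}), $|\Xi_W|\le C(b^2+d^2)$. The claim follows from $rb^2/d^2\le CN^2b^{0.08}$.

In the second case, $\gamma$ has type $\A$ or $\B$, and $W\ne W_*$. We first show that
\begin{equation}\label{sep}
|\Xi_W(0,X_0)-\Xi_{W_*}(0,0)|\ge c\bigl(\zeta|w|+b^{0.01}|\partial_X\Xi_W|\bigr).
\end{equation}
Both points lie in the middle parts of their cylinders. There are three possibilities.
\begin{itemize}
\item The cylinders are disjoint. Then the distance is at least $c(|w|+|\partial_X\Xi_W|)$.
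\item $W$ extends $W_*$, with next letter $(\pm,n')$. Then the distance is $\asymp|w|2^{-n'}$. Here $2^{-n'}\ge c\zeta$ and $|\partial_X\Xi_W|\le C|w|2^{-n'}$.
\item $W_*$ extends $W$, with next letter $(\pm,n')$. Then $2^{-n'}\ge cb^{0.01}\gg\zeta$ by (\ref{search}). So the distance is at least $cb^{0.01}|\partial_X\Xi_W|$, and $|\partial_X\Xi_W|\ge c|w|$.
\end{itemize}
This proves (\ref{sep}). On the other hand,
\[
\Xi_W(x_0,X_0)=\Phi_\gamma(x_0)=\Xi_{W_*}(0,0)+O(b^2+d^2).
\]
By (\ref{XiW}), replacing $x_0$ by $0$ in $\Xi_W$ costs another $O(b^2+d^2)$. Since $\zeta|w|\gg b^2$, it follows that $d^2$ is at least a constant times the right side of (\ref{sep}). In particular $d\ge b^{0.6}$. As $|\Xi_W|\le C(b+d^2)$ and $r/b^{0.01}\ll\theta$, the claim follows from (\ref{spread}).

In both cases (P) gives a branch $\psi$ of spread $O(\theta d)$. In the second case we may take $\gamma=V_{W_*}(Y,\cdot)$ and let $Y$ vary in $D_r$, since this changes the fold by only $O(b^{10})$. The second case does not use (H), so it also holds at level $0$.

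\smallskip
\emph{Step 2: escape from level $s+1$.} Let $z$ be the coordinate of level $s+1$. By (\ref{rescaled}), its recurrence $F$ extends to $|z|^2,|y|<cr/|w|$. This region contains all real returns along $W_*$. On it
\[
F(z,y)=z^2-2+O(N^{-8}+r|z|^2),
\]
the dependence on $y$ is $O(b^{10})$, and $F_z=2z(1+o(1))$ for $|z|\ge1/2$.

A real orbit with $z_j\ge2+1/N$ increases until it makes a return to the zone of level $s$ along a word other than $W_*$. At the start of that return, Step 1 gives a target with spread $O(\theta z)$. Going backwards, (P) multiplies the relative spread by $(1+o(1))z_{i+1}/2z_i^2\le0.6$ and adds $O(b^{10})$. So there is a target at time $j$, with spread $O(\theta z_j)$, that ends in a state of level $s$. This step also holds for $s=0$.

\smallskip
\emph{Step 3: returns along $W_*$ from types $\A$ and $\B$.} In the coordinate $z$, such a return has the form $z_1=F_\gamma(z_0)$. It is given by (\ref{rescaled}), with the difference between $\Phi_\gamma$ and a fold of type $\A$, divided by $\kappa w^2$, added on the right. This term has derivative $O(b^2/r|w|)=O(b^{0.8})$. Hence $F_\gamma'(z)=2z(1+o(1))$ for $|z|\ge1/2N$.

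For type $\B$, (\ref{split}) gives $z_1\asymp b^{-0.02}+z_0^2$. Discard the points with $|z_0|<1/N$. For the others, the target of Step 2 has spread $O(\theta z_1)=o(z_0^2)$. So (P) applies, and we end at level $s$.

For type $\A$, we have $z_1=z_0^2-2+O(N^{-8}+rz_0^2)$. Discard the points within $1/N$ of $\pm2$, or of a point that reaches $0$ in at most five steps of $z^2-2$. If $|z_0|>2$, then Step 2 and (P) apply again, and we end at level $s$.

If $|z_0|<2$, then $|z_1|\le2-1/2N^2$. The orbit therefore reaches the strip of level $s+1$, and then its zone, at a time greater than five. Denote the scales of that level by primes. At the first visit to the strip, the letters provide a target defined for all $X\in\mathbb D$ and $|y|<3$. By Cauchy's estimate in $X$ and implicit differentiation in $y$, its spread for $X\in D_{r'}$ is $O(r'+b'/\zeta')$. The steps between time $1$ and this visit have $|z|\ge1-o(1)$, so pulling back through them preserves this bound. The bound is far smaller than $N^{-2}$, and (P) applies at time $0$. We end in a state of level $s+1$.

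\smallskip
\emph{Step 4: the hole.} For type $\C$, we have $v_\gamma\ge cb^2$. After we discard the points with $d<|w|/N$, Step 1 covers all of $Z_\gamma$.

For type $\D$, the fold is negative on an interval of length $2h(1+O(N^{-4}))$. Outside it $d\ge|w|/N$, so Step 1 applies. Discard the points with $|\Phi_\gamma|\le b^5$ or $d<h/N_-$. A remaining point with $\Phi_\gamma<0$ reaches $[3,7.5]$ at a time $n\le10N$, along the segment of Lemma \ref{dwell}.

Step 2, applied one level lower, gives a target $T$ at that time with spread $O(\theta_-)$, where $\theta_-=e^{-0.07N_-}$. By Rouch\'e's theorem we can solve $x_n=T(X,x_{n-1})$ along the segment, obtaining $x_n$ as a function of $(x,X)$. Then $\Xi_n(x,x_n)$ has spread $O((\theta_-+h)h^2)=o(d^2)$. So (P) applies, and we end in a state of level $s-1$.

\smallskip
\emph{Step 5: counting.} Each $\psi$ is an inverse branch of an iterate, so it is univalent. Letters respect the strip and the zone, so all points of $\psi(Z_{\gamma'})$ follow the same words and lie in $Z_\gamma$.

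Intervals obtained in different cases are separated by their first word, by the sign of $\Phi_\gamma$, or by the sign of $|z_0|-2$. Within one case, the stopping time is determined by the words. Thus overlapping intervals come from branches of the same iterate that agree at a point, and they coincide. Since $\gamma$ is typical, the intervals cover almost all points that were not discarded, and the states $\gamma'$ are typical. This proves (ii), (iii) and (iv).

For (i), the letters with $M<n\le2M$ map all but a proportion $O(2^{-M})$ of $Z_\gamma$ onto curves over $\mathbb D$. On these curves, and on all curves obtained from them by further letters, the transported measure is uniform in the angle up to a factor $1+O(N\omega)$. Up to the same factor, the letter $(\pm,n)$ takes a proportion $2^{-n}$ of such a curve, and the zone takes a proportion $2^{1-M}$.

The four types therefore receive mass in the ratios
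\[
2^{-2}\ :\ 2^{-2}\ :\ 2\cdot2^{-3}\ :\ 2\sum_{n=4}^M2^{-n},
\]
up to $O(N\omega)$. The points that enter the zone immediately after the first letter contribute only $O(2^{-M})$. This proves (i). The same argument proves (i) at level $0$.
\end{proof}

We can now prove the theorem stated at the start of the section.

\medskip
\begin{proof}[Proof of Theorem \ref{thmA}]
Choose a point uniformly on a typical state of level $1$, and apply Proposition \ref{transitions} repeatedly. Stop on reaching level $0$ or a remainder. In the latter case, call the point \emph{lost}. Compositions of the maps $\psi$ are univalent. By Koebe's theorem, the conditional law on each state reached is therefore uniform up to a factor $1+O(\zeta/r)$, with the scales of its level.

\emph{One stay at a level.} Condition on the history up to an arrival at level $s\ge1$. Let $m$ be the expected number of states visited before the point leaves this level or is lost. By (i) and (ii), $m$ is finite. By (ii)--(iv), $m\ge c\zeta/N_s|w|\gg N_s^3$. By (i), the expected number of visits to each type is $m(\frac14+O(N_s^{-3}))$.

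Now use (ii)--(iv) and $h=2q_s|w|$. The probabilities of going up, going down and being lost add up to $1$, so they are, respectively,
\begin{equation}\label{walk}
\frac{L_{s-1}}{L_{s-1}+L_s}+O(N_{s-1}^{-1}),\qquad\frac{L_s}{L_{s-1}+L_s}+O(N_{s-1}^{-1}),\qquad O(N_{s-1}^{-1}).
\end{equation}

\emph{The walk.} Put $L_j^\pm=L_j\prod_{i=1}^j(1\pm2^{-i})$, so that $L_j^\pm\asymp L_j$. Define
\[
H^+(s)=\sum_{j<s}L_j^+,\qquad H^-(s)=\sum_{j\ge s}L_j^-,
\]
and give both functions the value $0$ on lost points. They are bounded, because $\sum L_j<3$. By (\ref{walk}), the expected increment of $H^\pm$ during a stay at level $s$ is
\[
2^{-s}\frac{L_{s-1}L_s}{L_{s-1}+L_s}\prod_{i<s}(1\pm2^{-i})+O(N_{s-1}^{-1})\ \ge\ c\,8^{-s}-\frac{C}{N_{s-1}}.
\]
This is positive for every $s$ if $N_0$ is large. So both functions give bounded submartingales.

Almost surely the walk either stops or tends to infinity, since each visit to a fixed level gives a fixed chance of descending directly to $0$. Submartingale convergence now gives two estimates.
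\begin{itemize}
\item The walk tends to infinity with probability at least $H^+(1)/\sup H^+\ge c$.
\item Given that it reaches level $S$, it later reaches level $0$ with probability at least $H^-(S)/H^-(0)\ge cL_S$.
\end{itemize}
By (i) and (S), a fixed positive proportion of every state of level $0$ lies in the basin of $\Gamma$. Thus, with probability at least a fixed multiple of $L_S$, the orbit reaches level $S$ and then converges to $\Gamma$.

\emph{Volumes.} Consider the states of level $1$ of one type with $x_{-3}\equiv y$, for $y$ in a small interval. They foliate an open subset of the cross-section. By Fubini's theorem, almost all of them are typical. Thicken this set slightly along the flow, and let $R$ be large enough for the cube to contain it.

All states of level at least $1$ lie in the compact square $\Sigma_1$ where both coordinates of level $1$ have modulus at most $3$. This square lies in the zone of level $0$ and has $x_{-1}<0$, so it misses $\Gamma$ by (S). Choose a small rational open ball that meets $\Gamma$, and whose forward orbits converge to $\Gamma$ without meeting $\Sigma_1$. Let $O_T$ be the set of points that visit this ball by time $T$.

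The numbers $\nu(O_T)$, $T\in\mathbb N$, are uniformly lower semicomputable. They increase to the measure $V$ of the basin. So $V$ is lower semicomputable, and it can be computed from $\mathcal K$.

Reaching level $S$ takes at least $S-1$ returns to the cross-section, and the return time is bounded below. An orbit that reaches level $S$ has not yet visited the ball. Hence there are rational constants $c_1,C_1>0$, which may depend on the system and on $R$, such that
\begin{equation}\label{late}
V-\nu(O_T)\ge c_1L_S\qquad\text{whenever }S>C_1(T+1).
\end{equation}

Given an oracle for $V$ and an integer $e$, search for $T$ with $\nu(O_T)>V-c_14^{-e}$. This search terminates. By (\ref{Ls}) and (\ref{late}), we cannot have $e=e(S)$ with $S>C_1(T+1)$. So we decide whether $e\in\mathcal K$ by inspecting finitely many terms of the enumeration. This proves (a).

For (b), use finitely many rational balls to build a computable smooth $\varphi$ that equals $1$ near $\Gamma$ and is supported in its basin. The time average of $\varphi$ is $1$ on the basin and $0$ elsewhere. By dominated convergence, $\int\varphi\,d\nu_T\to V$. Every weak$^*$ limit point of $\nu_T$ therefore gives $\varphi$ the non-computable integral $V$.
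\end{proof}

\section{The Lorenz system contains H\'enon-like families}

It remains to verify the hypothesis of Theorem \ref{thmA}. The notation of this section is independent of that of the previous one.

\begin{theorem}\label{thmB}
For every computable $\beta>0$, the Lorenz system contains computable H\'enon-like families of arbitrarily large size.
\end{theorem}

We first find the limit of the return map as $\rho\to\infty$, and then find a homoclinic tangency for this limit.

Put $\epsilon=(\sigma(\rho-1))^{-1/2}$. Use $\epsilon x/\sqrt2$, $\epsilon^2(\sigma z-x^2/2)$ and $t/\epsilon$ as the new $x$, $z$ and $t$. Then (\ref{lorenz}) becomes
\begin{equation}\label{duffing}
\ddot x+\epsilon(\sigma+1)\dot x=(1-z)x-x^3,\qquad\dot z=\epsilon\bigl((2\sigma-\beta)x^2-\beta z\bigr).
\end{equation}
The system is symmetric under $x\mapsto-x$. For $\epsilon=0$, it preserves both $z$ and
\[
H=\tfrac12\dot x^2-\tfrac12(1-z)x^2+\tfrac14x^4,
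\]
and it has the homoclinic loops $x=\pm\sqrt{2(1-z)}\,\mathrm{sech}(\sqrt{1-z}\,t)$. In general, $\dot H=-\epsilon(\sigma+1)\dot x^2+\frac12\dot zx^2$. Integrating $\dot H/\epsilon$ along a loop gives the Melnikov function
\[
\mathcal M(z,\sigma)=\tfrac43(3\sigma-2\beta-1)(1-z)^{3/2}-2\beta z(1-z)^{1/2}.
\]

\begin{lemma}\label{limit}
For bounded $\alpha$ and small $\epsilon$, there are parameters $\sigma(\alpha,\epsilon)$, continuous in $(\alpha,\epsilon)$ and tending to $(2\beta+1)/3$, and coordinates $(u,v)$ on a cross-section, with the following property. As $\epsilon\to0$, the map given by one loop followed by the symmetry converges to
\begin{equation}\label{logmap}
(u,v)\mapsto\bigl(u-v,\ v+\log(u-v)-\alpha\bigr).
\end{equation}
The convergence is $C^3$ in $(u,v,\alpha)$ on compact subsets of $\{u>0,\ u>v\}$.
\end{lemma}

\begin{proof}
Near $z=0$, the $z$-axis is a normally hyperbolic slow manifold. The Fenichel normal form \cite[Chapter 3]{Jon95} gives coordinates near it, of any prescribed finite smoothness jointly with $(\sigma,\epsilon)$, in which
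\[
\dot\xi=\lambda_+\xi,\qquad\dot\eta=\lambda_-\eta,\qquad\dot z=\epsilon(-\beta z+\xi\eta\chi).
\]
Here $\lambda_+>0>\lambda_-$ and $\chi$ are smooth functions. The coordinate $z$ is unchanged on the axis and for $\epsilon=0$.

At $\epsilon=0$ we have $H=k\xi\eta$ with $k$ smooth and, after a choice of signs, positive. Define $I=k\xi\eta$ for all $\epsilon$. The time derivative of $\log I$ is smooth and vanishes at $\epsilon=0$, so it is $\epsilon$ times a smooth function. Use $(I,z)$ as coordinates on the sections $\eta=\delta_0$ and $\xi=\delta_0$, for a fixed small $\delta_0$.

The passage from $\xi=\delta_0$ around a loop, followed by the symmetry, is a smooth map to $\eta=\delta_0$ of the form
\[
(I,z)\mapsto(I+\epsilon m,\ z+\epsilon n).
\]
At $I=\epsilon=0$ we have $m=\mathcal M$. If also $z=0$, then $n=(2\sigma-\beta)\int x^2\,dt=4(2\sigma-\beta)$.

Next consider the passage near the axis, for $\epsilon^3\le I\le\epsilon^2$. Put $\ell=\log(1/\epsilon)$, and use $\log\xi$ as time. The equations for $(\log I,z)$ then have right sides equal to $\epsilon$ times functions with bounded derivatives. The time interval has length $O(\ell)$. Freezing $(\log I,z)$ in the right sides, we find that
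\begin{equation}\label{local}
\log I\text{ changes by }O(\epsilon\ell),\qquad z\text{ changes by }-\epsilon\beta zT(I,z)+O(\epsilon^2\ell^2).
\end{equation}
These estimates hold with derivatives in $(\log I,z,\sigma)$. The function $T$ is the passage time for $\epsilon=0$. As for any nondegenerate saddle of a planar Hamiltonian, $T=T_1\log I+T_2$ with $T_1,T_2$ smooth, and here $T_1(0,z)=-(1-z)^{-1/2}$.

Since $\partial_\sigma\mathcal M\ne0$, the equation $m=0$ at $I=0$ defines $\sigma=\sigma_\epsilon(z)$ near $(2\beta+1)/3$. Let $n_\epsilon(z)$ be the corresponding value of $n$, which is close to $4(\beta+2)/3$. The equation
\[
n_\epsilon(z_0)=\beta z_0\,T(2\epsilon^2\beta^2z_0,\,z_0)
\]
has a unique solution $z_0\in[\ell^{-2},\ell^{-1/2}]$, because the derivative of its right side is $\asymp\ell$. This solution is continuous in $\epsilon$, and $z_0\asymp1/\ell$. Set
\[
I_0=2\epsilon^2\beta^2z_0,\qquad T_0=T(I_0,z_0),\qquad z_*=z_0(1+\alpha/T_0),\qquad\sigma=\sigma_\epsilon(z_*).
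\]
On the section $\xi=\delta_0$, write $I=I_0u$ and $z=z_*+\epsilon\beta z_0v$.

We have $m=0$ at $(0,z_*)$, and $\partial_zm\to-2\beta$. So the new value of $u$ is $\bar u=u-v+o(1)$. By (\ref{local}), the change in $v$ is
\[
\frac{n_\epsilon(z_*)-\beta z_*T(I_0\bar u,z_*)}{\beta z_0}+o(1).
\]
Here $n_\epsilon(z_*)=\beta z_0T_0+o(z_0)$ and $z_*T(I_0\bar u,z_*)=z_0(T_0+\alpha-\log\bar u+o(1))$. So the change is $\log\bar u-\alpha+o(1)$.

A derivative in $u$ acts as a bounded multiple of a derivative in $\log I$. Derivatives in $v$ and $\alpha$ bring the small factors $\epsilon\beta z_0$ and $z_0/T_0$. Hence all the $o(1)$ terms are small in $C^3$.
\end{proof}

The map (\ref{logmap}) preserves area, and is equivalent to the reversible recurrence
\begin{equation}\label{logrec}
u_{i+1}-2u_i+u_{i-1}=\alpha-\log u_i.
\end{equation}

\begin{lemma}\label{logtangency}
For every large $m$, there is $\alpha$ near $\alpha_*=-1-\log2$ at which (\ref{logrec}) has a positive saddle orbit of period $m$ with a quadratic homoclinic tangency. The homoclinic orbit is positive, and the tangency unfolds generically with $\alpha$.
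\end{lemma}

\begin{proof}
The orbits will consist of long arcs joined at very small values of $u$. Let $|\alpha-\alpha_*|<1$.

To construct an arc, prescribe complex $u_0,u_m$ of modulus at most $1$. Then (\ref{logrec}), for $0<i<m$, reads
\[
u=\mathcal G(\log u-\alpha)+(\text{linear interpolation of }u_0,u_m).
\]
Here $\mathcal G$ is the positive Green operator of the second difference, and $(\mathcal G1)_i=i(m-i)/2$. Let $a_i=i(m-i)\log m$, and consider the set $|u_i/a_i-3/4|\le1/2$. On it, $(\log u_i-\alpha)/\log m$ is within $o(1)$ of $[1,2]$. So the right side maps this set into itself. It has Lipschitz constant at most $2/\log m$ in the norm $\max|u_i|/a_i$.

There is thus a unique arc in this set, and it is holomorphic in the data. Write $u_1=A(u_0,u_m)$. By symmetry, $u_{m-1}=A(u_m,u_0)$. We have $\mathrm{Re}\,A\ge\frac14(m-1)\log m$.

Consecutive arcs with endpoints $y_k$ form an orbit provided that
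\begin{equation}\label{bounce}
y_k=\exp\bigl(\alpha+2y_k-A(y_k,y_{k-1})-A(y_k,y_{k+1})\bigr).
\end{equation}
The right side maps the unit ball of $\ell^\infty(\mathbb Z)$ into the ball of radius $e^{-m}$. By Cauchy's estimates it is a strong contraction there. Its fixed point is constant, and is positive for real $\alpha$. This gives the periodic orbit.

A bounded solution of the linearized recurrence along this orbit gives a fixed vector for the derivative of the contraction, and so it vanishes. Thus no multiplier has modulus $1$. As the map preserves area, the orbit is a saddle.

Now impose (\ref{bounce}) only for $k\ge0$, replacing $A(y_0,y_{-1})$ by a number $X$ with $|X-1/2|<1/4$. The same contraction gives $y_0=S(X,\alpha)$, with $S$ holomorphic and $|S|\le e^{-m}$. It also shows that $y_k$ tends to the periodic value. Hence the graph $(u_0,u_1)=(X,S)$ lies in the stable manifold. By reversibility, the graph $(u_{-1},u_0)=(S,X)$ lies in the unstable manifold.

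The splitting between the image of the second graph and the first graph is
\[
2X-\log X+\alpha-2S(X,\alpha).
\]
Without its last term, this function has a nondegenerate double zero at $(1/2,\alpha_*)$, and its derivative in $\alpha$ is $1$. The implicit function theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix a large odd $m$. By Lemmas \ref{limit} and \ref{logtangency}, the tangency persists for all small $\epsilon$, at a value $\alpha(\epsilon)$ that is continuous in $\epsilon$. Since $m$ is odd, the periodic orbit lifts to a single symmetric orbit of the flow. So the Lorenz system has a connected curve of generically unfolding quadratic homoclinic tangencies in the $(\sigma,\rho)$-plane.

Let $D$ be the product of the two multipliers. The flow has negative divergence, so $0<D<1$. By Lemma \ref{limit}, $D\to1$ as $\epsilon\to0$. Thus $D$ is not constant along the curve. Near some point of the curve, the splitting $d$ of the tangency and $t=-\log D$ are therefore analytic coordinates on the parameter plane. We choose such a point $(0,t_0)$ with $t_0$ rational.

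Take an analytic cross-section of the periodic orbit, with holomorphic coordinates $(x,y)$ in which the local unstable and stable manifolds are $y=0$ and $x=0$. We use the standard boundary value problem near a saddle \cite[Chapter 3]{SSTC}, whose solution by contraction also applies to complex data. In a small bidisc, an orbit segment of length $k$ is determined by $(y_0,x_k)$ and depends holomorphically on them and on the parameters. For some $\theta<1$,
\[
|x_i|\le C\theta^{k-i},\qquad|y_i|\le C\theta^i,\qquad C^{-k}\le|\partial x_0/\partial x_k|\le C\theta^k.
\]

The homoclinic excursion is a map $(x,y)\mapsto(\bar x,\bar y)$ from a small neighbourhood $\Pi$ of a point on the unstable axis to a neighbourhood of a point $(0,y^+)$. At the tangency $\partial\bar x/\partial x=0$, so $\partial\bar y/\partial x\ne0$. We can therefore use $X=\bar y-y^+$ and $y$ as coordinates on $\Pi$. Then $\bar x=\Psi(X,y)$, where $\Psi(\cdot,0)$ has a nondegenerate critical point with critical value $d$.

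Consider a segment of length $k$ that starts with $y_0=y^++Y$ and ends in $\Pi$ with coordinate $X$. By the estimates above, it is determined by $(Y,X)$. Write $x_0=U(Y,X)$ and $y_k=V(Y,X)$; both are $O(\theta^k)$. If $\Pi$ is small, the excursion followed by such a segment is the first return to $\Pi$. Successive returns satisfy $G=0$, with this $U$ and with $P(Y,X)=\Psi(X,V(Y,X))$.

The function $J$ is the Jacobian of a segment followed by the excursion. It is positive for real data, since return maps of flows preserve orientation. The segment stays exponentially close to the saddle away from its ends, so $\log J=-kt+O(1)$. The real parts of $\log J$ and $\log U_{X'}$ are $O(k)$ on a fixed polydisc, so their gradients are $O(k)$. In the notation of Lemma \ref{rescale},
\[
g=d+O(\theta^k),\qquad\lambda/k=t+O(1/k),\qquad\delta=O(k\theta^k+e^{-kt_0/2}),
\]
uniformly on a fixed complex neighbourhood of $(0,t_0)$. For large $k$, the lemma gives a H\'enon-like family of size $kt_0$ contained in the Lorenz system.

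Finally, once finitely many rational neighbourhoods and the integer $k$ are fixed, every object in this construction is obtained from the flow by contractions and nondegenerate holomorphic equations. This includes the saddle, its local manifolds, the base parameter $(0,t_0)$, and the functions $U$ and $V$. Hence the family is computable.
\end{proof}

The Main Theorem follows from Theorems \ref{thmA} and \ref{thmB}.

\begin{thebibliography}{99}

\bibitem{AA90} S.~Aubry and G.~Abramovici. Chaotic trajectories in the standard map. The concept of anti-integrability. \emph{Physica D}, 43:199--219, 1990.

\bibitem{AL22} A.~Avila and M.~Lyubich. Lebesgue measure of Feigenbaum Julia sets. \emph{Ann. of Math.}, 195:1--88, 2022.

\bibitem{BMP} M.~Benedicks, M.~Martens, and L.~Palmisano. Newhouse laminations. arXiv:1811.00617, 2018.

\bibitem{BeY} P.~Berger and J.-C. Yoccoz. \emph{Strong regularity}. Ast\'erisque 410, 2019.

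\bibitem{BY06} M.~Braverman and M.~Yampolsky. Non-computable Julia sets. \emph{J. Amer. Math. Soc.}, 19:551--578, 2006.

\bibitem{BKNS} H.~Bruin, G.~Keller, T.~Nowicki, and S.~van Strien. Wild Cantor attractors exist. \emph{Ann. of Math.}, 143:97--130, 1996.

\bibitem{Fow84} A.~C. Fowler. Analysis of the Lorenz equations for large $r$. \emph{Stud. Appl. Math.}, 70:215--233, 1984.

\bibitem{GRZ} D.~S. Gra\c{c}a, C.~Rojas, and N.~Zhong. Computing geometric Lorenz attractors with arbitrary precision. arXiv:1702.04059, 2017.

\bibitem{GZ15} D.~S. Gra\c{c}a and N.~Zhong. An analytic system with a computable hyperbolic sink whose basin of attraction is non-computable. arXiv:1409.1163, 2014.

\bibitem{GZ24} D.~S. Gra\c{c}a and N.~Zhong. Robust non-computability of dynamical systems and computability of robust dynamical systems. \emph{Log. Methods Comput. Sci.}, 20(2):19, 2024.

\bibitem{GZB09} D.~S. Gra\c{c}a, N.~Zhong, and J.~Buescu. Computability, noncomputability and undecidability of maximal intervals of IVPs. \emph{Trans. Amer. Math. Soc.}, 361:2913--2927, 2009.

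\bibitem{Hir26} D.~Hirota. When basin probabilities become noncomputable in replicator dynamics. arXiv:2612.02944, 2026.

\bibitem{Jon95} C.~K.~R.~T. Jones. Geometric singular perturbation theory. In \emph{Dynamical Systems}, Lecture Notes in Math. 1609, pages 44--118. Springer, 1995.

\bibitem{Lor63} E.~N. Lorenz. Deterministic nonperiodic flow. \emph{J. Atmos. Sci.}, 20:130--141, 1963.

\bibitem{PT93} J.~Palis and F.~Takens. \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}. Cambridge University Press, 1993.

\bibitem{Pok86} L.~A. Pokrovskii. Solution of the system of Lorenz equations in the asymptotic limit of large Rayleigh numbers. II. \emph{Theoret. and Math. Phys.}, 67:490--507, 1986.

\bibitem{RY20} C.~Rojas and M.~Yampolsky. How to lose at Monte Carlo: a simple dynamical system whose typical statistical behavior is non-computable. In \emph{Proc. 52nd ACM Symposium on Theory of Computing}, 2020.

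\bibitem{RY26} C.~Rojas and M.~Yampolsky. The computational capacity of the logistic family. arXiv:2611.03028, 2026.

\bibitem{SSTC} L.~P. Shilnikov, A.~L. Shilnikov, D.~V. Turaev, and L.~O. Chua. \emph{Methods of Qualitative Theory in Nonlinear Dynamics, Part I}. World Scientific, 1998.

\bibitem{Tuc02} W.~Tucker. A rigorous ODE solver and Smale's 14th problem. \emph{Found. Comput. Math.}, 2:53--117, 2002.

\bibitem{Wei00} K.~Weihrauch. \emph{Computable Analysis: an Introduction}. Springer, 2000.

\end{thebibliography}

\end{document}
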